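\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,titlesec}
\titleformat{\subsection}[runin]{\normalfont\bfseries}{\thesubsection.}{.5em}{}[.]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\ee}{\mathbf e}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fk}{\mathfrak k}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
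\newcommand{\hs}[1]{\lVert #1\rVert_{\mathrm{HS}}}
\newcommand{\ind}[1]{\mathbf 1(#1)}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}

\title{Quantum Diffusion Implies Wigner--Dyson Statistics for Three-Dimensional Band Matrices with Cauchy Disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study real symmetric random band matrices and Anderson models on $\Z^3$ whose diagonal contains a Cauchy term. The band width and the strength of the disorder are arbitrary and fixed. Suppose that the resolvent of the infinite-volume operator is diffusive at an energy $E$, in the sense of two estimates on its second and fourth moments. We prove that the eigenvalues near $E$ on a large torus then converge to the bulk process of the GOE, and that the eigenvectors are equidistributed and Gaussian. This is a metallic counterpart of Minami's theorem, which derives Poisson statistics from exponential decay of the resolvent. As in that theorem, the resolvent estimates are the hypothesis; we do not verify them. The proof uses no small parameter.
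\end{abstract}

\section{Introduction}

Let $H$ be a real symmetric random operator on $\ell^2(\Z^3)$ of finite range, such as a random band matrix or the Anderson model, and let $G=(H-E-\ii\eta)^{-1}$. If $E$ lies in the metallic phase, the magnitude of $G$ is expected to follow the diffusion approximation
\begin{equation}\label{intro1}
\eta\sum_x e^{\ii p\cdot x}\,\E|G_{0x}|^2\;\approx\;\nu\,\frac{\eta}{\eta+p\cdot Dp}\qquad(\eta\downarrow0),
\end{equation}
where $\nu/\pi$ is the density of states and $D$ is the diffusion matrix. Thus $|G_{0x}|^2$ should be of order $|x|^{-1}$ up to distances of order $\eta^{-1/2}$, which suggests that
\begin{equation}\label{intro2}
\sum_x\E|G_{0x}|^4\;\lesssim\;\eta^{-1/2}.
\end{equation}

Now place the same model on a torus of side $L$. A diffusing particle crosses it in time $L^2$. The corresponding \emph{Thouless energy} $L^{-2}$ is much larger than the level spacing $L^{-3}$. A basic principle of the theory of disordered metals \cite{Th,Ef,AS} asserts that the local eigenvalue statistics are then those of the Gaussian orthogonal ensemble (GOE), however strong the disorder may be. The corresponding principle for insulators is Minami's theorem \cite{Mi}: exponential decay of fractional moments of $G$ implies Poisson statistics.

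In this paper we prove the metallic principle for operators whose diagonal contains a Cauchy term of any positive strength. We assume \eqref{intro1}, with a logarithmically small error, and \eqref{intro2}. Both are statements about expectations in infinite volume. We deduce GOE statistics at the fixed energy $E$ (Theorem~\ref{thm:GOE}), and Gaussian, equidistributed eigenvectors (Theorem~\ref{thm:vec}).

For band matrices, a diffusion approximation of the form \eqref{intro1} was first proved in \cite{EKYY}, on the basis of the fluctuation averaging theorem of Erd\H{o}s, Knowles and Yau \cite{EKY}. Diffusion and bulk universality are now known for band width $W\ge L^{1/2+\varepsilon}$ in dimension one \cite{YY,ER} and $W\ge L^{\varepsilon}$ in higher dimensions \cite{DYYY2,DYYY3}. For the Anderson model with fixed weak disorder, absolutely continuous spectrum was recently obtained in \cite{OAI}, and Gao \cite{Gao} has proposed a proof of diffusion that builds on it. Yang and Yin \cite{YaYi} proved GOE statistics for disorder strength between $L^{-1/2+\varepsilon}$ and $L^{-\varepsilon}$, and announced the case of fixed weak Gaussian disorder. All these results require a small parameter, and the proofs of universality control the resolvent down to nearly the level spacing. To our knowledge, no earlier theorem derives GOE statistics on Euclidean tori from resolvent estimates for the infinite-volume operator.

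To see the main difficulty, consider the direct sum of two independent copies of $H$. It satisfies \eqref{intro1} and \eqref{intro2} whenever $H$ does, but its eigenvalues do not repel. In a connected model such a splitting could still appear at large scales. The sites could fall into two interpenetrating sets, depending on the disorder, that exchange almost no current at energy $E$. Averaged quantities do not detect such sets. To exclude them we need a form of fluctuation averaging in which the weights may depend on $H$. We show that
\begin{equation}\label{intro3}
\sup_{|a_x|,|b_y|\le1}\ \frac1{L^3}\Bigl|\sum_{x,y}a_xb_yM_{xy}\Bigr|
\end{equation}
is small, where $M_{xy}$ is the fluctuation of $\eta|G_{xy}|^2$ created when $\eta$ is divided by $e$. Each $M_{xy}$ is as large as $\eta|G_{xy}|^2$ itself, so that, as in \cite{EKY}, the gain comes from cancellations.

A second difficulty is that the hypotheses only reach the Thouless energy, at which an energy window still contains about $L$ eigenvalues. We cross the remaining scales in one step. We show that an eigenvector is almost orthogonal to every vector that can be computed from a slightly perturbed operator and a very noisy copy of the eigenvector. We then show that the error in Stein's characterization of the Gaussian law is the scalar product with such a vector.

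Several tools come from earlier work. Exact averaging over Cauchy potentials is due to Lloyd \cite{Ll}, and a dynamical version appears in \cite{Sa}. Resolvent flows with a moving spectral parameter were developed in \cite{vSW,YY}. The Laplacian with weights $\eta|G_{xy}|^2$ and its quadratic drift are central to \cite{OAI,YaYi}. Gao \cite{Gao} uses a stationary diffusion of the potential, and approximate versions of Lemma~\ref{lem:quenched} and of the monotonicity \eqref{mono}. Our estimate of \eqref{intro3} is modelled on the use of matrix martingales \cite{Tr} in randomized Gaussian elimination \cite{KS}. The argument for the eigenvectors is inspired by \cite{BS,El}. The limit process is identified by a theorem of Bourgade and Huang \cite{BH}.

The paper is organized as follows. Section~\ref{sec:setup} defines the model, Section~\ref{sec:main} states the results, and Section~\ref{sec:outline} outlines the proof, which occupies Sections~\ref{sec:flow}--\ref{sec:loop}. Three elementary resolvent estimates are proved in Appendix~\ref{app}.

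\section{Setup}\label{sec:setup}

Let $A=(a_{xy})_{x,y\in\Z^3}$ be a real symmetric random matrix with a translation invariant law, whose entries are independent apart from the symmetry. We assume that all entries have finite moments of every order, and that for some fixed $W$
\begin{equation}\label{model}
a_{xy}=0\ \text{ if }|x-y|>W,\qquad a_{xy}\neq0\ \text{ almost surely if }|x-y|=1.
\end{equation}
For $\mu>0$ we set $H_\mu:=A+\diag(v)$, where the $v_x$ are independent of $A$ and of each other, with the Cauchy density $\mu/(\pi(v^2+\mu^2))$. The off-diagonal entries grow sublinearly, so $H_\mu$ is almost surely essentially self-adjoint. For $L>2W$ the same prescription defines an $N\times N$ matrix on the torus $(\Z/L\Z)^3$, where $N:=L^3$.

\begin{example}
If $A$ is the adjacency matrix, $H_\mu$ is the Anderson model with Cauchy potential, known as the Lloyd model. If $a_{xy}=s_{xy}^{1/2}\zeta_{xy}$, where the $\zeta_{xy}$ are Gaussians or random signs and $s_{xy}$ is a profile of range $W$ that is positive on nearest neighbours, then $H_\mu$ is a random band matrix plus a Cauchy diagonal. The latter may be arbitrarily weak.
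\end{example}

We fix $E\in\R$ and $\lambda>0$. For a pair $(\mu,\eta)$ we define on the torus
\[
G:=(H_\mu-E-\ii\eta)^{-1},\qquad \Pi:=\im G=\eta G^*G,\qquad\rho_x:=\Pi_{xx},\qquad m_{xy}:=\eta|G_{xy}|^2.
\]
The same objects on $\Z^3$ carry a superscript $\infty$. Note that $G=G^T$, that $\Pi$ is real and positive definite, and that
\begin{equation}\label{ward}
\sum_ym_{xy}=\rho_x,\qquad\eta\sum_y\Pi_{xy}^2\le\rho_x .
\end{equation}

The Cauchy density is the Poisson kernel of the lower half-plane. Hence, if $F$ is bounded and holomorphic there and continuous up to $\R$, then
\begin{equation}\label{lloyd}
\E F(v_x)=F(-\ii\mu).
\end{equation}
In particular $\E\rho_0^\infty=\nu(\mu+\eta)$, where $\nu(\Lambda):=\E\im(A-E-\ii\Lambda)^{-1}_{00}\in(0,1/\Lambda]$. The same formula holds on the torus, with a function that converges to $\nu(\cdot)$ locally uniformly. We abbreviate $\nu:=\nu(\lambda)$.

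We write $\av f:=N^{-1}\sum_xf_x$ and $\ee_k(x):=e^{2\pi\ii k\cdot x/L}$ for $k\in\Z^3$. Functions are identified with diagonal matrices. The symbol $\norm\cdot$ denotes the Euclidean or the operator norm, and $a\cdot b:=\sum_xa_xb_x$. Constants $C,c>0$ may depend on the model and on $E$, but not on $L$.

\section{Diffusive energies and main result}\label{sec:main}

Set $\eta_0:=\min\{\lambda,1\}/2$. We call $(\mu,\eta)$ \emph{admissible} if $0<\eta\le\eta_0$ and $\lambda-\eta\le\mu\le\lambda$.

\begin{definition}[Diffusive energy]\label{def:diff}
The energy $E$ is \emph{diffusive} for $H_\lambda$ if there are a positive definite $3\times3$ matrix $D$ and a constant $C$ such that, for all admissible $(\mu,\eta)$ and all $p\in[-\pi,\pi]^3$,
\begin{gather}
|Q(p)-\Theta(p)|\;\le\;\frac{C}{|\log\eta|^4}\min\Bigl\{1,\frac{|p|^2}\eta\Bigr\},\label{D2}\\
\sum_x\E|G^\infty_{0x}|^4\;\le\;C\eta^{-1/2}.\label{D4}
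\end{gather}
Here $Q(p):=\sum_xe^{\ii p\cdot x}\,\E m^\infty_{0x}/\E\rho_0^\infty$ and $\Theta(p):=\eta/(\eta+p\cdot Dp)$.
\end{definition}

Let $E_1\le\dots\le E_N$ be the eigenvalues of $H_\lambda$ on the torus, with real orthonormal eigenvectors $\psi_j$.

\begin{theorem}[Wigner--Dyson statistics]\label{thm:GOE}
Suppose that $E$ is diffusive for $H_\lambda$. As $L\to\infty$, the point process $\sum_j\delta_{N\nu(E_j-E)}$ converges in law to the bulk GOE process $\mathrm{Sine}_1$ of intensity $1/\pi$. Its correlation measures of all orders converge vaguely.
\end{theorem}

Let $\mathcal V_\kappa$ be the set of real unit vectors in the span of those $\psi_j$ for which $|E_j-E|\le\kappa/N$. A supremum over the empty set is zero.

\begin{theorem}[Eigenvectors]\label{thm:vec}
Suppose that $E$ is diffusive for $H_\lambda$. Let $\rho$ be defined by the pair $(\lambda,L^{-2})$, and let $\gamma$ be a standard Gaussian. For every $\kappa>0$, $k\in\Z^3\setminus\{0\}$ and bounded continuous $f$, we have in probability
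\begin{gather}
\sup_{\psi\in\mathcal V_\kappa}\Bigl|\sum_x\ee_k(x)\psi_x^2\Bigr|\longrightarrow0,\label{que}\\
\sup_{\psi\in\mathcal V_\kappa}\Bigl|\frac1{N\nu}\sum_x\rho_x\,f\bigl(\sqrt{N\nu/\rho_x}\;\psi_x\bigr)-\E f(\gamma)\Bigr|\longrightarrow0.\label{gauss}
\end{gather}
\end{theorem}

Thus $N\psi_x^2$ has the Porter--Thomas law, modulated by the local density of states $\rho_x/\nu$. We shall see that $\rho_x$ is uniformly integrable. It follows that every set of $o(N)$ sites carries mass $o(1)$.

\begin{remark}\label{rem:scope}
The theorems are conditional. The estimates \eqref{D2} and \eqref{D4} are expected to hold in the interior of the metallic phase, with a power of $\eta$ in place of $|\log\eta|^{-4}$, but we do not prove them for any choice of the parameters. The related weak-disorder estimates of \cite{OAI,Gao} concern uniform potentials, and do not have this form. The dimension enters mainly through the exponent in \eqref{D4}.
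\end{remark}

\section{Outline of proof}\label{sec:outline}

From now on $E$ is diffusive. We regard $m$ as the conductance matrix of a random network. In Section~\ref{sec:flow} we reveal the Cauchy potential gradually while decreasing $\eta$. The network then follows a closed equation, up to a martingale. The proof continues in five steps.
\begin{enumerate}
\item We compare the torus with $\Z^3$ (Section~\ref{sec:transfer}). At $\eta=R^2L^{-2}$ the squared error is $o(R^{-2})$. This is just enough to reach every fixed multiple of the Thouless energy.
\item We bound the martingale in the norm \eqref{intro3}, with errors that are summable over all scales (Section~\ref{sec:fluct}).
\item We exclude a splitting of the network (Section~\ref{sec:erg}). A function that is almost harmonic at the Thouless energy is followed back to larger $\eta$. By diffusion it cannot vary on intermediate scales, and by \eqref{model} it cannot vary between neighbouring sites.
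\item We prove Theorem~\ref{thm:vec} (Section~\ref{sec:vec}).
\item We integrate by parts in the potential. By Theorem~\ref{thm:vec}, this yields the loop equations of the GOE (Section~\ref{sec:loop}).
\end{enumerate}

The following definition describes the errors that we can afford.

\begin{definition}[Negligible quantity]
A nonnegative deterministic quantity, depending on $L$ and on an admissible pair $(\mu,\eta)$, is \emph{negligible} if the following hold uniformly in $\mu$.
\begin{itemize}
\item[(i)] It is at most $C(\eta^c+(L^2\eta)^{-c})$ for $\eta\ge L^{-2}$.
\item[(ii)] It tends to zero as $L\to\infty$, uniformly for $L^2\eta$ in compact subsets of $(0,\infty)$.
\end{itemize}
\end{definition}

Finite sums and positive powers of negligible quantities are negligible. For fixed $t>0$, the sum of a negligible quantity over the scales $\eta=e^{-j}\in[tL^{-2},\eta_1]$ tends to zero as $L\to\infty$ and then $\eta_1\to0$.

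\section{Warmup: the Cauchy flow}\label{sec:flow}

Let $v_x(\cdot)$ be independent symmetric Cauchy processes, so that $v_x(\mu)$ has scale $\mu$. Fix an admissible pair $(\mu,\eta_*)$ and set $\Lambda:=\mu+\eta_*$. The \emph{flow ending at $(\mu,\eta_*)$} is
\[
G=\bigl(A+\diag v(\Lambda-\eta)-E-\ii\eta\bigr)^{-1},\qquad\eta=e^{-s}\in[\eta_*,\eta_0].
\]
Every pair $(\Lambda-\eta,\eta)$ on the flow is admissible. By \eqref{lloyd}, $G$ is a bounded martingale in $s$, and it has no continuous part. A jump of $v_u$ of size $h$ produces the jump
\[
\Delta G_{xy}=-\tau\,G_{xu}G_{uy},\qquad\tau=\frac1{1/h+G_{uu}}=\frac1{w+\ii\rho_u},
\]
where all coefficients are evaluated just before the jump. The jump intensity $\eta\,\dd s\,\dd h/(\pi h^2)$ equals $\eta\,\dd s\,\dd w/\pi$, and
\begin{equation}\label{tau}
\int|\tau|^2\,\frac{\dd w}\pi=\frac1{\rho_u},\qquad\int\tau^2\,\dd w=0.
\end{equation}
With $n_{xy}:=\eta G_{xy}^2$, It\^o's formula therefore gives
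\begin{equation}\label{flow}
\dd m=(m\rho^{-1}m-m)\,\dd s+\dd M,\qquad\dd n=-n\,\dd s+\dd\widetilde M,
\end{equation}
where $M$ and $\widetilde M$ are matrix martingales.

As a first application, we show that the averaged estimate \eqref{D2} implies diffusion in a typical sample. Set $\widehat m(p):=\sum_xe^{\ii p\cdot x}m_{0x}$.

\begin{lemma}\label{lem:quenched}
Let $I\subset[j,j+1]$, $j\ge1$, be a time interval of the flow. Then, uniformly in $p$,
\[
\int_I\E\,\frac{|\widehat m^\infty(p)-\rho_0^\infty\Theta(p)|^2}{\rho_0^\infty}\,\dd s\;\le\;Cj^{-4}.
\]
\end{lemma}

\begin{proof}
For $p$ in the dual torus, \eqref{flow} and translation invariance give $\partial_s\E\widehat m=\E(|\widehat m|^2/\rho_0)-\E\widehat m$. By Lemma~\ref{lem:local}, the integrated identity passes to $\Z^3$. Since $\partial_s\Theta=\Theta^2-\Theta$, the integrand of the lemma equals
\[
\nu(\Lambda)\bigl[\partial_s(Q-\Theta)+(1-2\Theta)(Q-\Theta)\bigr].
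\]
The claim follows from \eqref{D2}.
\end{proof}

\section{From $\Z^3$ to the torus}\label{sec:transfer}

We identify the torus with a cube in $\Z^3$ centred at the origin, and extend vectors by zero. Let $B_r:=[-rL,rL]^3\cap\Z^3$.

\subsection{Above the Thouless energy}
The comparison of the two resolvents rests on a monotonicity of the Dirichlet form of the network.

\begin{proposition}\label{prop:transfer}
There is a function $q=q_L(\eta)$ satisfying
\begin{equation}\label{q}
q\le\frac C{L^2\eta},\qquad\lim_{R\to\infty}\limsup_{L\to\infty}R^2q_L(R^2L^{-2})=0,
\end{equation}
such that for every admissible pair with $\eta\ge L^{-2}$ there is a coupling of $G$ and $G^\infty$ with
\[
\frac1{|B_{1/16}|}\sum_{x\in B_{1/16}}\eta\,\E\norm{G\delta_x-G^\infty\delta_x}^2\;\le\;q .
\]
\end{proposition}

\begin{proof}
Let $B:=B_{1/4}$ and $\Lambda:=\mu+\eta$, and let $\eta_1\in[\eta,\eta_0]$ be independent of $L$. Let $\widehat G$ be the resolvent on $\Z^3$ that has potential $v_x(\mu)$ and absorption $\gamma_x=\eta$ in $B$, and potential $v_x(\Lambda-\eta_1)$ and absorption $\gamma_x=\eta_1$ outside $B$. Then $\widehat\rho_x:=\im\widehat G_{xx}=\sum_y\gamma_y|\widehat G_{xy}|^2$. By \eqref{lloyd}, $\widehat G$ is a conditional expectation of $G^\infty$. Hence
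\begin{equation}\label{pyth}
\E|G^\infty_{xy}|^2=\E|\widehat G_{xy}|^2+\E|G^\infty_{xy}-\widehat G_{xy}|^2
\end{equation}
and
\begin{equation}\label{escape}
\eta\,\E\norm{(G^\infty-\widehat G)\delta_x}^2=\E\widehat\rho_x-\eta\,\E\norm{\widehat G\delta_x}^2\le q_x:=\eta_1\sum_{y\notin B}\E|\widehat G_{xy}|^2 .
\end{equation}
We make the same construction on the torus, with the same entries in $B_{1/3}$. By Lemma~\ref{lem:local}, for $x\in B$ the two versions of $\widehat G\delta_x$ differ by $O(L^{-20})$ in $L^2$. It is therefore enough to estimate the average of $q_x$.

For real $f$ supported in $B$ define
\[
\mathcal E(f):=\frac12\sum_{x,y}\gamma_x\gamma_y\,\E|\widehat G_{xy}|^2(f_x-f_y)^2=\E\Bigl[\eta\sum_x\widehat\rho_xf_x^2-\eta^2\sum_{x,y}|\widehat G_{xy}|^2f_xf_y\Bigr].
\]
We run the flow at the sites of $B$ only, keeping $\Lambda$ fixed. By \eqref{tau},
\begin{equation}\label{mono}
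\partial_\eta\mathcal E(f)=\E\sum_{u\in B}\frac1{\widehat\rho_u}\Bigl(\widehat\rho_uf_u-\eta\sum_y|\widehat G_{uy}|^2f_y\Bigr)^2\ge0 .
\end{equation}
So $\mathcal E(f)$ is at most its value at $\eta=\eta_1$, where the model is translation invariant. That value is $\eta_1\nu(\Lambda)(2\pi)^{-3}\int(1-Q)|\widehat f|^2\dd p$. Let $f_x=\Phi(x/L)$ with smooth $\Phi$, and set $I_\Phi:=\int\nabla\Phi\cdot D\nabla\Phi$. By \eqref{D2},
\begin{equation}\label{upper}
\mathcal E(f)\le L\,\nu(\Lambda)\,I_\Phi\bigl(1+C|\log\eta_1|^{-4}+o(1)\bigr).
\end{equation}
First choose $f=1$ on $B_{1/5}$. The pairs $x\in B_{1/5}$, $y\notin B$ in $\mathcal E(f)$ give
\begin{equation}\label{first}
\eta\sum_{x\in B_{1/5}}q_x\le CL .
\end{equation}
With $\eta_1=\eta_0$ this proves the first bound in \eqref{q}.

Next let $\eta=R^2L^{-2}$ with $R$ large, and choose $f=1$ on $B_{1/16}$ with support in $B_{1/8}$. We show that the \emph{short} pairs, those with $|x-y|\le L/\sqrt R$, nearly exhaust \eqref{upper}. Short pairs with $f_x\ne f_y$ lie in $B_{1/5}$ and satisfy $(f_x-f_y)^2\le C/R$. By \eqref{pyth}, \eqref{escape} and \eqref{first}, replacing $\widehat G$ by $G^\infty$ changes their contribution by at most $CL/R$. By \eqref{D2}, the law of $\sqrt\eta\,z$ under the weights $\E m_{0z}^\infty/\nu(\Lambda)$ converges, as $L\to\infty$, to the law $\pi_D$ with Fourier transform $(1+p\cdot Dp)^{-1}$. The contribution of the short pairs, divided by $L$, is therefore asymptotically at least
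\[
\frac\nu2\int_{|z|<\sqrt R}R^2\,\norm{\Phi(\cdot+z/R)-\Phi}_{L^2}^2\,\pi_D(\dd z)-\frac CR .
\]
Since $\pi_D$ has covariance $2D$, this tends to $\nu I_\Phi$ as $R\to\infty$. The pairs $x\in B_{1/16}$, $y\notin B$ are not short. Hence \eqref{upper} gives
\[
\limsup_{R\to\infty}\limsup_{L\to\infty}\frac\eta L\sum_{x\in B_{1/16}}q_x\le C|\log\eta_1|^{-4}.
\]
Since $\eta/L=R^2/N$ and $\eta_1$ is arbitrary, the second claim in \eqref{q} follows.
\end{proof}

\subsection{At the Thouless energy}
We shall use that, for $a,b\in\C$ and $\theta>0$,
\begin{equation}\label{elem}
|a|^2\,\ind{|a|>\theta}\le4|a-b|^2+16\,\theta^{-2}|b|^4 .
\end{equation}

\begin{lemma}\label{lem:approx}
Fix $\delta>0$, and let $L^2\eta$ lie in a fixed compact subset of $(0,\infty)$. For large $L$ and admissible $(\mu,\eta)$ there are random matrices $\Psi$ and $F$ such that
\[
\E\hs{\sqrt\eta\,G-\Psi}^2+\eta\,\E\hs{G-F}^2\le\delta N,\qquad\E\sum_{x,y}\bigl(|(\Psi^*\Psi)_{xy}|^4+|F_{xy}|^4\bigr)\le C_\delta L^4 .
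\]
\end{lemma}

\begin{proof}
For a matrix $X$ with columns $X_x$ set $\mathcal C(X):=\sum_x(X_x\otimes X_x)(X_x\otimes X_x)^*$. Then
\[
\hs{\mathcal C(X)}^2=\sum_{x,y}|(X^*X)_{xy}|^4,\qquad\sum_{x,y}|(X^TX')_{xy}|^4\le\hs{\mathcal C(X)}\hs{\mathcal C(X')},
\]
and $\hs{\mathcal C(UX)}\le\norm U^4\hs{\mathcal C(X)}$.

Let $\eta_R:=R^2L^{-2}$ and $K:=\eta_R/\eta$, with $R$ large. Let $G_R$ be the resolvent of the same matrix $H_\mu$ at $E+\ii\eta_R$. Cover the torus by a bounded number of translates of $B_{1/16}$, and assign each site to one of them. Apply Proposition~\ref{prop:transfer} to each translate. Let the $x$-th column of $\Psi_R$ be the corresponding vector $\sqrt{\eta_R}\,G_R^\infty\delta_x$, restricted to the torus. Then
\[
\E\hs{\sqrt{\eta_R}\,G_R-\Psi_R}^2\le Cq_L(\eta_R)N,\qquad\norm{\Psi_R}\le C\eta_R^{-1/2},\qquad\E\hs{\mathcal C(\Psi_R)}^2\le CL^4 .
\]
For the last bound we used the triangle inequality over the translates, together with \eqref{D4}.

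The matrix $U:=K^{-1/2}GG_R^{-1}$ has norm at most $\sqrt K$, and $\sqrt\eta\,G=U\sqrt{\eta_R}\,G_R$. Moreover, $G=G_R+\ii(\eta-\eta_R)G_R^TG$. We set
\[
\Psi:=U\Psi_R,\qquad F:=\ii(\eta-\eta_R)(\eta\eta_R)^{-1/2}\,\Psi_R^T\Psi .
\]
The two squared errors in the lemma are at most $C(Kq_L(\eta_R)+K^{-1})N$. By \eqref{q}, their sum is at most $\delta N$ for a large fixed $R$. The fourth moments are at most $C_RL^4$.
\end{proof}

\begin{lemma}\label{lem:heavy}
The quantities $\E\sum_xm_{0x}\ind{|G_{0x}|>\eta^{1/8}}$ and $\E\sum_xm_{0x}\min\{1,\eta|x|\}$ are negligible.
\end{lemma}

\begin{proof}
Letting $p\to0$ in \eqref{D2}, we find
\begin{equation}\label{second}
\sum_x|x|^2\,\E m^\infty_{0x}\le C/\eta .
\end{equation}
For $\eta\ge L^{-2}$, both quantities are at most $C(q+\eta^{1/4})$, by Proposition~\ref{prop:transfer}, \eqref{elem}, \eqref{D4} and \eqref{second}. If $L^2\eta$ lies in a compact set, the first is at most $4\delta+C_\delta\eta^{3/4}L$ by Lemma~\ref{lem:approx} and \eqref{elem}, and the second is at most $C\eta L$.
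\end{proof}

\section{Fluctuation averaging}\label{sec:fluct}

We consider a flow on the torus. For an integer time $j$ of the flow, let $I_j$ be the part of $[j,j+1]$ on which it is defined. Quantities attached to $I_j$ are regarded as functions of $\eta=e^{-j}$.

\subsection{The diagonal entries}
We first show that $\rho$ is almost constant along the flow.

\begin{lemma}\label{lem:rho}
The quantities $\E\sup_{s\in I_j}|\rho_0(s)-\rho_0(j)|$ and $\E\rho_0\ind{\rho_0>\eta^{-1/32}}$ are negligible.
\end{lemma}

\begin{proof}
By Davis' inequality it suffices to bound $\E(\sum|\Delta\rho_0|^2)^{1/2}$, where the sum runs over the jumps in $I_j$. Let $\theta:=\eta^{1/8}$. Call a jump at $u$ \emph{light} if $|G_{0u}|\le\theta\le\rho_u$. By \eqref{tau} and \eqref{ward}, the light jumps contribute at most $C\theta$ to $\E\sum|\Delta\rho_0|^2$.

For the other jumps we use $\rho_0=\eta\norm{G\delta_0}^2$. This gives $|\Delta\rho_0|\le2\sqrt{\rho_0J}+J$, where $J:=\eta\norm{\Delta G\delta_0}^2=|\tau|^2|G_{0u}|^2\rho_u$. Summing over these jumps, we get
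\[
\E\sum J=\int_{I_j}\E\sum_um_{0u}\ind{|G_{0u}|>\theta\text{ or }\rho_u<\theta}\,\dd s .
\]
This is negligible, by Lemma~\ref{lem:heavy} and $\E\sum_um_{0u}\ind{\rho_u<\theta}=\E\rho_0\ind{\rho_0<\theta}\le\theta$. Doob's inequality for the martingale $G\delta_0$ gives $\E\sup_{I_j}\rho_0\le C$. The first claim now follows from the Cauchy--Schwarz inequality.

For the second claim we may assume that $\eta$ is small. Let $\rho_0'$ be the value on the flow at the earlier scale $2\eta^{1/32}$. Then $\rho_0'\le\eta^{-1/32}/2$, so that $\rho_0\ind{\rho_0>\eta^{-1/32}}\le2|\rho_0-\rho_0'|$. We sum the first claim over the intermediate scales.
\end{proof}

For families of random variables with values in the upper half-plane $\C_+$, we write $Z\approx Z'$ if
\[
\E|\im Z-\im Z'|+\E|u(Z)-u(Z')|\longrightarrow0\qquad\text{for all }u\in C_c(\C_+).
\]

\begin{lemma}[Local law]\label{lem:LL}
Fix $t>0$. Let $\eta=tL^{-2}$, let $(\mu,\eta)$ be admissible, and set $g^\varepsilon_x:=(H_\mu-E-\ii\varepsilon)^{-1}_{xx}$. Then $G_{00}\approx g_0^\varepsilon$ as $L\to\infty$ and then $\varepsilon\to0$. Moreover, the following hold as $L\to\infty$.
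\begin{itemize}
\item[(i)] The variable $\rho_0$ is uniformly integrable, and the law of $(G_{00},v_0)$ weighted by $\rho_0$ is tight in $\C_+\times\R$. The limiting bounds do not depend on $t$.
\item[(ii)] For $u\in C_c(\C_+\times\R)$ and $k\in\Z^3$, both $\av{u(G_{xx},v_x)\ee_k}-\delta_{k0}\E u(G_{00},v_0)$ and $\av{\rho\,\ee_k}-\delta_{k0}\nu$ tend to zero in $L^1$.
\item[(iii)] Suppose that two such matrices, possibly with different $t$ and $\mu$, have the same $A$, and that their potentials satisfy $v_x-v_x'\to0$ in probability for each $x$. Then $G_{00}\approx G'_{00}$.
\end{itemize}
\end{lemma}

\begin{proof}
Construct the flows ending at $(\mu,\eta)$ and at $(\mu,\varepsilon)$ from the same Cauchy processes. By Lemma~\ref{lem:rho}, \eqref{lloyd} and Lemma~\ref{lem:hol}, the final $00$-entry of each flow is close, in the sense of $\approx$, to its value at a small fixed scale $\eta_1$. At that scale the two potentials differ by Cauchy variables of scale $\varepsilon-\eta$. By Lemma~\ref{lem:local}, a diagonal resolvent entry at a fixed scale is approximated in $L^1$, uniformly in $L$, by a continuous function of the entries in a bounded neighbourhood. This proves $G_{00}\approx g_0^\varepsilon$.

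The same locality, applied to $g^\varepsilon$, gives (iii), and gives (ii) by the law of large numbers. Claim (i) follows from $|g^\varepsilon|\le1/\varepsilon$ and from the tightness of $|G_{00}|$; see \eqref{frac}.
\end{proof}

\subsection{The off-diagonal entries}
For a matrix $X$ let $\norm X_\square:=\sup_{|b|\le1}\av{|Xb|}$, which is the norm in \eqref{intro3}. Set
\[
\omega_j:=\sup_{s\in I_j}\bigl(\norm{M(s)-M(j)}_\square+\norm{\widetilde M(s)-\widetilde M(j)}_\square\bigr).
\]

\begin{proposition}\label{prop:fluct}
The quantity $\E\omega_j$ is negligible.
\end{proposition}

\begin{proof}
All martingales are started from zero at time $j$. Entry by entry,
\begin{equation}\label{Mformula}
\dd M=\eta\bigl(2\re(\overline G\,\dd G)+\dd[G,\overline G]-\dd\av{G,\overline G}\bigr),\qquad\dd\widetilde M=\eta\bigl(2G\,\dd G+\dd[G,G]\bigr),
\end{equation}
where the two brackets are the quadratic covariation and its compensator.

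\emph{Step 1: truncation.} Let $\theta:=\eta^{1/8}$ and $T:=\eta^{-1/32}$, and set
\[
G'_{xu}:=G_{xu}\,\ind{|G_{xu}|\le\theta,\ \rho_x\le T,\ T^{-1}\le\rho_u\le T}.
\]
Let $X$ be the compensated sum of the jumps $-\tau G'_{xu}G'_{yu}$, and let $Y:=G-G(j)-X$. Each jump of $X_{xy}$ is either zero or the jump of $G_{xy}$. By \eqref{tau} and \eqref{ward},
\[
\frac{e^{-j}}N\sum_{x,y}\E[Y_{xy},\overline Y_{xy}]\le\frac CN\int_{I_j}\E\sum_{x,u}m_{xu}\ind{G'_{xu}\ne G_{xu}}\,\dd s .
\]
This is negligible by Lemmas~\ref{lem:heavy} and~\ref{lem:rho}. Define $M'$ by \eqref{Mformula}, with $X$ in place of $G$ in all differentials. Let $\sigma_{xy}^2$ be the value of $\E|G_{xy}|^2$ at the end of $I_j$. The inequalities of Davis, Doob and Cauchy--Schwarz give
\[
\E\sup|M_{xy}-M'_{xy}|\le Ce^{-j}\sigma_{xy}\bigl(\E[Y_{xy},\overline Y_{xy}]\bigr)^{1/2},\qquad\E\sup|M'_{xy}|\le Ce^{-j}\sigma_{xy}^2 .
\]
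By the first bound, $\E\sup\norm{M-M'}_\square$ is negligible. Partition the torus into boxes with sides between $e^j$ and $3e^j$, using a single box if $L\le3e^j$. By the second bound and Lemma~\ref{lem:heavy}, the entries of $M'$ joining different boxes are negligible too. It remains to bound the operator norm of the restriction $M'_B$ of $M'$ to one box $B$.

\emph{Step 2: the operator norm.} A jump of $M'$ at $u$ is $\re(Z_1+Z_2)$, where
\[
Z_1=-2\tau\,D_u(\eta\overline G)D_u,\qquad Z_2=\eta|\tau|^2ww^T,\qquad D_u:=\diag(G'_{\cdot u}),\qquad w_x:=|G'_{xu}|^2 .
\]
We have $\norm{\eta G}\le1$ and $\eta\norm w^2\le\theta^2\rho_u$, and $|\tau|\le1/\rho_u\le T$ whenever $D_u\ne0$. Hence $\norm{Z_1}+\norm{Z_2}\le3T\theta^2$, and
\[
Z_1Z_1^*\le4\theta^2|\tau|^2|D_u|^2,\qquad Z_2Z_2^*\le T\theta^2\eta|\tau|^2ww^* .
\]
Sum over $u$ and integrate against $\eta\,\dd w/\pi$ in the jump variable. By \eqref{tau} and \eqref{ward}, both resulting matrices have absolute row sums at most $4T^2\theta^2$. For a complex symmetric matrix $Z$ we have $(\re Z)^2\le\re(ZZ^*)$. Thus, with $\varsigma:=Ce^{-3j/32}$, the jumps of $M'$ have norm at most $\varsigma$, and its predictable quadratic variation has rate at most $\varsigma^2$. Both bounds pass to $M_B'$.

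For a jump $\Delta$, the Golden--Thompson inequality gives
\[
\tr e^{\pm(M'_B+\Delta)/\varsigma}\le\tr e^{\pm M'_B/\varsigma}\bigl(1\pm\Delta/\varsigma+\Delta^2/\varsigma^2\bigr).
\]
By It\^o's formula and Gronwall's inequality, $\E\tr e^{\pm M'_B/\varsigma}\le e|B|$. Doob's inequality now yields $\E\sup\norm{M_B'}\le C\varsigma\log(2|B|)\le Cj\varsigma$, which is negligible.

The real and imaginary parts of $\widetilde M$ are treated in the same way, with $G$, $\tau^2$ and $(G'_{xu})^2$ in place of $\overline G$, $|\tau|^2$ and $|G'_{xu}|^2$.
\end{proof}

\section{Ergodicity at the Thouless energy}\label{sec:erg}

The next result says that the states in a Thouless window only see the macroscopic averages of an observable. It holds for all observables simultaneously.

\begin{proposition}\label{prop:erg}
For every $\delta>0$ there is $t_\delta>0$ with the following property. Fix $t>0$, let $\eta=tL^{-2}$, and let $(\mu,\eta)$ be admissible. For large $L$, with probability at least $1-\delta$, every function $f$ with $|f|\le1$ satisfies
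\begin{equation}\label{erg}
\frac\eta N\hs{\Pi^{1/2}f\,\Pi^{1/2}}^2\le\delta+2\sum_{|k|^2\le t/t_\delta}|\av{\rho f\ee_k}| .
\end{equation}
\end{proposition}

By \eqref{ward}, the left-hand side is always at most $\av{\rho|f|^2}$. So \eqref{erg} also controls its expectation.

Fix a smooth even $\chi:\R^3\to[0,1]$ that equals $1$ near $0$ and is supported in the unit ball. Let $S_\ell$ be the convolution with Fourier multiplier $\chi(\ell p)$, and let $|S_\ell|$ be the convolution with the absolute value of its kernel. By Lemma~\ref{lem:LL}(ii), there is a constant $C_0$ such that, for every fixed $r\in(0,1]$,
\begin{equation}\label{C0}
\P\bigl(\max_x(|S_{rL}|\rho)_x\le C_0\nu\bigr)\longrightarrow1 .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:erg}]
We use the flow ending at $(\mu,tL^{-2})$, with final time $s_*$. Fix $r\in(0,1]$, a large $R$ and a large integer $s_1$. We write $o(1)$ for a quantity whose supremum over the function $a$ below has vanishing expectation as $L\to\infty$, then $s_1\to\infty$, and then $R\to\infty$. The size of a function is measured by $\av{|\cdot|}$.

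\emph{Step 1: following a function backwards.} Let $\cL:=\rho-m$ be the Laplacian of the network. By \eqref{flow} we have $\dd\rho=\dd M\mathbf 1$ and
\[
\dd\cL=(\cL-\cL\rho^{-1}\cL)\,\dd s+\dd\bigl(\diag(M\mathbf 1)-M\bigr).
\]
Given $a$ with $|a|\le1$, solve $\partial_sb_s=\rho_s^{-1}\cL_sb_s$ backwards from $b_{s_*}=a$. Since $\rho^{-1}m$ is a Markov matrix, $|b_s|\le1$ and $|\partial_sb_s|\le2$. For $u_s:=\cL_sb_s$ the quadratic terms cancel:
\[
\dd u=u\,\dd s+\dd\bigl(\diag(M\mathbf 1)-M\bigr)b,\qquad\dd(\rho b)=u\,\dd s+b\,\dd M\mathbf 1 .
\]
The function $b_s$ is not adapted, but it is Lipschitz in $s$. We may therefore integrate by parts pathwise on each $I_j$. With $\Omega_s:=\sum_{j\ge\lfloor s\rfloor}\omega_j$ and $h:=m_{s_*}a$, we obtain
\begin{equation}\label{back}
\av{|u_s-e^{s-s_*}u_{s_*}|}\le C\sum_{j\ge\lfloor s\rfloor}e^{s-j}\omega_j,\qquad\av{|\rho_sb_s-h-e^{s-s_*}u_{s_*}|}\le C\Omega_s .
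\end{equation}
Here $|u_{s_*}|\le2\rho_{s_*}$. By Proposition~\ref{prop:fluct}, $R^2\Omega_{s_1}=o(1)$.

\emph{Step 2: intermediate scales.} Let $S^s:=S_{Re^{s/2}}$, and define $s_2$ by $Re^{s_2/2}=rL$. Then $e^{s_2-s_*}=tr^2/R^2$. We claim that
\begin{equation}\label{LP}
\av{|S^{s_1}h-S_{rL}h|}\le Ctr^2+o(1).
\end{equation}
For $s\in[s_1,s_2]$ and $\eta=e^{-s}$, define a kernel $\phi$ by
\[
\widehat\phi(p):=-\frac{\partial_s\,\chi(Re^{s/2}p)}{1-\Theta(p)} .
\]
As a function of $Rp/\sqrt\eta$, the multiplier $R^{-2}\widehat\phi$ is supported in a fixed annulus and has uniformly bounded derivatives. Therefore
\begin{equation}\label{phi}
\norm\phi_{\ell^1}\le CR^2,\qquad\norm{\phi-\phi(\cdot-y)}_{\ell^1}\le CR^2\min\{1,\sqrt\eta\,|y|/R\}.
\end{equation}
Similarly, $\norm\phi_{\ell^2}\le C_R\eta^{3/4}$, the kernels $\phi$ and $\partial_sS^s$ have absolute second moments at most $C_R/\eta$, and $S^s$ and $\partial_sS^s$ have bounded $\ell^1$-norms. On the torus we use the periodized kernels. Set
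\[
d_x(z):=\sum_ym_{xy}\bigl(\phi(z-x)-\phi(z-y)\bigr)+\rho_x\,\partial_sS^s(z-x).
\]
Then $\sum_xb_xd_x=\phi*u+(\partial_sS^s)(\rho b)$, and hence
\[
\dd\bigl(S^s(\rho b)\bigr)=\Bigl(\sum_xb_xd_x-\phi*u+S^su\Bigr)\dd s+S^s(b\,\dd M\mathbf 1).
\]
We integrate over $[s_1,s_2]$. By \eqref{back} and \eqref{phi}, the last three terms contribute at most $Ctr^2\av{\rho_{s_*}}+CR^2\Omega_{s_1}$. By \eqref{back} we may replace $\rho_sb_s$ by $h$ at both endpoints. So \eqref{LP} follows once we show that
\begin{equation}\label{dsum}
\int_{s_1}^{s_2}\E\norm{d_0}_{\ell^1}\,\dd s=o(1).
\end{equation}

Let $d_0^\infty$ be the analogous function on $\Z^3$. Its Fourier transform is $\widehat\phi\,(\rho_0^\infty\Theta-\widehat m^\infty)$. Lemma~\ref{lem:quenched}, Plancherel's identity and the Cauchy--Schwarz inequality give $\int_{I_j}\E\norm{d_0^\infty}_{\ell^2}\dd s\le C_Re^{-3j/4}j^{-2}$. By \eqref{second}, $\E\sum_z|z|^2|d_0^\infty(z)|\le C_R/\eta$. Splitting the sum over $z$ at $|z|=j^{4/7}e^{j/2}$, we get
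\[
\int_{I_j}\E\norm{d_0^\infty}_{\ell^1}\,\dd s\le C_R\,j^{-8/7},
\]
which is summable in $j$.

To compare $d_0$ with the periodization of $d_0^\infty$, choose a site at which the summand in Proposition~\ref{prop:transfer} is at most $q$, and translate it to the origin. We have $|m-m^\infty|\le2\eta|G^\infty||G-G^\infty|+\eta|G-G^\infty|^2$ entrywise. By \eqref{phi} and \eqref{second}, the two functions differ by at most $C(R\sqrt q+R^2q)$ in expected $\ell^1$-norm. Substitute $\eta=\varrho^2L^{-2}$, where $\varrho\ge R$. By \eqref{q} and Fatou's lemma, the integral of this error is asymptotically at most
\[
C\int_R^\infty\bigl(R\sqrt{\bar q(\varrho)}+R^2\bar q(\varrho)\bigr)\frac{\dd\varrho}\varrho,\qquad\bar q(\varrho)=o(\varrho^{-2}).
\]
This tends to zero as $R\to\infty$, which proves \eqref{dsum}.

\emph{Step 3: bounded scales.} We work at time $s_*/2$, and write $b:=b_{s_*/2}$. By \eqref{back}, both $\av{|\cL b|}$ and $\av{|\rho b-h|}$ tend to zero as $L\to\infty$, uniformly in $a$. Since $\Pi=\eta GG^*$, the trace norm of $[b,\Pi]$ is at most
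\[
2\eta\hs{[b,G]}\hs G\le CN\av{|\cL b|}^{1/2}\av\rho^{1/2}.
\]
The trace norm dominates the sum of the absolute values along any diagonal. Thus, for each fixed $y$, we have $\av{|\Pi_{x,x+y}||b_x-b_{x+y}|}\to0$. By Lemma~\ref{lem:rho}, $\rho$ differs from its final value by a quantity that vanishes in $L^1$, so it is uniformly integrable. Lemma~\ref{lem:coupled} then gives $\av{\rho_x|b_x-b_{x+y}|}\to0$. The kernel of $S^{s_1}$ is summable and independent of $L$, so that
\[
\av{|S^{s_1}h-b\,S^{s_1}\rho|}=o(1).
\]
Approximating $\rho$ by $\im g^\varepsilon$ and using the law of large numbers, we also find $\av{|S^{s_1}\rho-\nu|}=o(1)$. Together with \eqref{LP}, this gives
\[
\limsup_{L\to\infty}\E\sup_{|a|\le1}\av{|\nu b-S_{rL}h|}\le Ctr^2 .
\]

\emph{Step 4: conclusion.} We return to time $s_*$. We multiply the last difference by $\rho/\nu$, and use \eqref{C0} and Lemma~\ref{lem:LL}(i). This shows that there is $t_\delta>0$ such that, if $tr^2\le t_\delta$ and $L$ is large, then with probability at least $1-\delta/2$
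\[
\sup_{|a|\le1}\av{|ma-\nu^{-1}\rho\,S_{rL}(ma)|}\le\delta/2 .
\]
Take $r^2=\min\{1,t_\delta/t\}$ and $a=f$. Expanding $S_{rL}$ in plane waves, we get
\[
|\av{\overline f\,mf}|\le\frac\delta2+\frac{\av\rho}\nu\sum_{|k|^2\le t/t_\delta}|\av{\rho f\ee_k}| .
\]
By \eqref{flow}, $\norm n_\square\le e^{-s_*/2}\av{\rho_{s_*/2}}+C\Omega_{s_*/2}$, which tends to zero in probability. Since $2\eta\Pi_{xy}^2=m_{xy}-\re n_{xy}$ and $\av\rho\to\nu$, the estimate \eqref{erg} follows.
\end{proof}

\section{Proof of Theorem \ref{thm:vec}}\label{sec:vec}

Fix $\kappa$, and let $\psi$ be a measurably chosen element of $\mathcal V_\kappa$. All statements refer to the event that this set is nonempty; off that event we set $\psi=0$. Since the choice is arbitrary, convergence in probability for $\psi$ implies uniform convergence over $\mathcal V_\kappa$.

\subsection{Equidistribution}
Let $\eta=tL^{-2}$. Write $H_\lambda=H'+\diag(v'')$, where $H'$ has the law of $H_{\lambda-\eta}$ and $v''$ is an independent Cauchy potential of scale $\eta$. We have $\ind{|H_\lambda-E|\le\kappa/N}\le(2\kappa/N)\im(H_\lambda-E-\ii\kappa/N)^{-1}$. Let $J\ge0$ be a random matrix such that $(J,H')$ is independent of $v''$. Then \eqref{lloyd} gives
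\begin{equation}\label{iso}
\E\,\psi\cdot J\psi\le\frac CN\,\E\tr\bigl(J\,\im(H'-E-\ii\eta)^{-1}\bigr).
\end{equation}
For any Hermitian $H$ and $K\ge1$, the projection $P=\ind{|H-E|\le K\eta}$ and the matrices $\Pi_\eta=\im(H-E-\ii\eta)^{-1}$ satisfy
\begin{equation}\label{window}
P\le2K^2\eta\,\Pi_\eta,\qquad(1-P)\Pi_\eta\le2K^{-1}\Pi_{K\eta},\qquad\Pi_\eta\le K\Pi_{K\eta}.
\end{equation}
We apply this to $H'$. Since $|\psi\cdot\ee_k\psi|\le\norm{P\ee_k\psi}+\norm{(1-P)\psi}$, we find
\[
\E|\psi\cdot\ee_k\psi|^2\le CK^2\,\E\,\frac\eta N\hs{\Pi_\eta^{1/2}\ee_k\Pi_\eta^{1/2}}^2+\frac CK .
\]
For $t<t_\delta$, Proposition~\ref{prop:erg} and Lemma~\ref{lem:LL}(ii) bound the right-hand side by $CK^2\delta+C/K+o(1)$. This proves \eqref{que}.

\subsection{A stationary perturbation}
Fix a large $K$, and set
\[
\eta:=K^2L^{-2},\qquad\eta':=KL^{-2},\qquad\mu:=\lambda-L^{-2}.
\]

\begin{proposition}\label{prop:pert}
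For every $\delta>0$ there is $c=c(K,\delta)>0$ such that the following holds for large $L$. There are matrices $H^0$ and $H^1$, both with the law of $H_\mu$, and a random matrix $Y$. The pair $(H^0,H^1)$ is translation invariant in law, has a common $A$, and its potentials at a given site differ by a quantity that tends to zero in probability. With $G^0:=(H^0-E-\ii\eta)^{-1}$ and $G^1:=(H^1-E-\ii\eta')^{-1}$, we have
\begin{equation}\label{pert1}
\eta\,\E\hs{\E[G^1|H^0]-G^0}^2+\eta\,\E\hs{G^1-Y}^2\le\delta N,
\end{equation}
and for every $b\in\C^N$
\begin{equation}\label{pert2}
\P\bigl(\eta\norm{Yb}>\sqrt{2K}\,\norm b\ \big|\ H^0\bigr)\le e^{-cL}.
\end{equation}
\end{proposition}

Note that $\eta\norm{G^1}$ is typically of order $K$. So \eqref{pert2} says that a given vector is exponentially unlikely to overlap the eigenvectors of $H^1$ near $E$, up to an error that is small in Hilbert--Schmidt norm.

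\begin{proof}
\emph{Step 1: the dynamics.} For $0\le t\le\eta-\eta'$ let $\eta_t:=\eta-t$, and let $G$ be the resolvent of $H=A+\diag v(t)$ at $E+\ii\eta_t$, where $v(t)$ is defined below. By Schur's formula, $\Sigma_x:=v_x-1/G_{xx}\in\C_+$ does not depend on $v_x$, and $1/\rho_x=|v_x-\Sigma_x|^2/\im\Sigma_x$. Let $\vartheta:\C_+\to[0,1]$ be the square of a smooth function of compact support. Set $\vartheta_x:=\vartheta(\Sigma_x)$ and $\alpha_x:=\vartheta_x/\rho_x$. Let $\sigma(v):=-2v/(v^2+\mu^2)$ be the logarithmic derivative of the Cauchy density. With independent Brownian motions $\beta_x$, we solve
\[
\dd v_x=\sqrt{\alpha_x}\,\dd\beta_x+\tfrac12\bigl(\partial_{v_x}\alpha_x+\alpha_x\sigma(v_x)\bigr)\dd t,
\]
starting from the potential of $H^0$. At every time the generator is symmetric with respect to the product Cauchy law, so this law is preserved. The coefficients are smooth and bounded by $C_\vartheta(1+|v_x|)$, so that $v_x$ changes by $o(1)$. We let $H^1$ be the final matrix.

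Since $\partial_{v_x}\rho_x=-2\rho_x\re G_{xx}$, we have $\partial_{v_x}\alpha_x=2\alpha_x\re G_{xx}$. With $\dd B:=\diag(\sqrt\alpha\,\dd\beta)$, It\^o's formula gives
\begin{equation}\label{lang}
\dd G=-G\,\dd B\,G+GfG\,\dd t,\qquad f_x:=-\ii(1-\vartheta_x)-\tfrac12\alpha_x\sigma(v_x).
\end{equation}
Let $\delta'>0$. We claim that, for a suitable $\vartheta$,
\begin{equation}\label{drift}
\eta^2\int_0^{\eta-\eta'}\E\hs{GfG}^2\,\dd t\le\delta'N
\end{equation}
for large $L$. Recall that $\hs{GfG}=\eta_t^{-1}\hs{\Pi^{1/2}f\Pi^{1/2}}$. Let $\widetilde\vartheta$ be an even cutoff function on $\R$, and set $f_x':=-\frac12\alpha_x\sigma(v_x)\widetilde\vartheta(v_x)$. Since $\vartheta_x\sigma(v_x)^2/\rho_x\le C_\vartheta$, Lemma~\ref{lem:LL}(i) shows that $\E\av{\rho|f-f'|^2}$ is as small as we like if first $\vartheta$ and then $\widetilde\vartheta$ equal $1$ on large enough sets. The function $f'$ is bounded, and $\rho_xf_x'$ is a function of $(G_{xx},v_x)$ in $C_c(\C_+\times\R)$. It has mean zero, because $\sigma$ is odd and $\vartheta_x$ does not depend on $v_x$. By Lemma~\ref{lem:LL}(ii) and Proposition~\ref{prop:erg}, the contribution of $f'$ vanishes in the limit for each value of $L^2\eta_t\in[K,K^2]$. Dominated convergence gives \eqref{drift}. This bounds the first term of \eqref{pert1}.

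\emph{Step 2: removing the strong directions of the noise.} Define $\cK:\R^N\to\R^N\otimes\R^N$ by
\[
\cK\delta_x:=\sqrt{\alpha_x}\,\Pi^{1/2}\delta_x\otimes\Pi^{1/2}\delta_x,
\]
so that $\hs{G\diag(\sqrt\alpha\,\xi)G}=\eta_t^{-1}\norm{\cK\xi}$. For a large constant $\Gamma$ set
\[
J:=\ind{\cK^*\cK\le\Gamma L},\qquad P_\Gamma:=\ind{|H-E|\le\Gamma\eta}.
\]
We claim that $\Gamma$ can be chosen so that, at all times,
\begin{equation}\label{trunc}
\E\hs{\cK(1-J)}^2+\eta\,\E\hs{(1-P_\Gamma)G}^2\le\delta'N .
\end{equation}
The second term is at most $CN/\Gamma$. For the first, consider the Lipschitz map $\mathcal T(y):=y\otimes y/\norm y$. The operator $\cK$ has the same singular values as $\delta_x\mapsto\sqrt{\vartheta_x}\,\mathcal T(\sqrt{\eta_t}\,G\delta_x)$. Apply Lemma~\ref{lem:approx} with accuracy $\delta''$. Define $\widetilde\cK$ by replacing $\sqrt{\eta_t}\,G\delta_x$ with $\Psi\delta_x$, or with zero if $\norm{\Psi\delta_x}^2\le\delta''$. The expected squared Hilbert--Schmidt error of this replacement is at most $C\delta''N$, and $\E\hs{\widetilde\cK^*\widetilde\cK}^2\le C_{\delta''}L^4$. Singular values are $1$-Lipschitz from the Hilbert--Schmidt norm to $\ell^2$. Applying \eqref{elem} to them, we get
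\[
\E\hs{\cK(1-J)}^2\le C\delta''N+C_{\delta''}N/\Gamma .
\]
This proves \eqref{trunc}.

\emph{Step 3: the matrix $Y$.} Let $\dd B':=\diag(\sqrt\alpha\,J\dd\beta)$. Let $Y$ be the final value of the solution of
\[
\dd Y=-G\,\dd B'\,P_\Gamma Y,\qquad Y(0)=G^0 .
\]
We have $\alpha_x\norm{G\delta_x}^2\le1/\eta_t$, and $J$ is a projection. Hence, for any adapted $Z$, the quadratic variations of $G\,\dd B\,Z$ and of $G\,\dd B'Z$ in Hilbert--Schmidt norm are at most $\hs Z^2\dd t/\eta_t$. By \eqref{lang},
\[
\dd(G-Y)=-G\,\dd B\,(1-P_\Gamma)G-G(\dd B-\dd B')GP_\Gamma-G\,\dd B'P_\Gamma(G-Y)+GfG\,\dd t .
\]
Now \eqref{drift}, \eqref{trunc} and Gronwall's inequality give $\eta\,\E\hs{G^1-Y}^2\le C_K\delta'N$. This proves \eqref{pert1}.

Finally, let $y:=Y(t)b$. By It\^o's formula,
\[
\dd\log\norm y^2\le\frac{\dd t}{\eta_t}+\dd\mathcal M,\qquad\dd\mathcal M:=-\frac{2\re(\overline y\cdot G\,\dd B'P_\Gamma y)}{\norm y^2}.
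\]
We may write $G\overline y=\Pi^{1/2}y'$ and $P_\Gamma y=\Pi^{1/2}y''$, where $\norm{y'}\norm{y''}\le2\Gamma K\norm y^2$. The numerator then equals $2\re\bigl((y'\otimes y'')\cdot\cK J\dd\beta\bigr)$. Since $\norm{\cK J}^2\le\Gamma L$, the total quadratic variation of $\mathcal M$ is at most $C_{K,\Gamma}L\eta\le C'_{K,\Gamma}/L$. Hence $\P(\mathcal M>\log2\,|\,H^0)\le e^{-cL}$. Since $\int\dd t/\eta_t=\log K$ and $\norm{y(0)}\le\norm b/\eta$, we obtain \eqref{pert2}.
\end{proof}

\subsection{Stein's identity}
Let $g_x:=(H_\lambda-E-\ii L^{-2})^{-1}_{xx}$. We prove a statement slightly stronger than \eqref{gauss}, which it implies by Lemma~\ref{lem:LL}(i).

\begin{proposition}\label{prop:gauss}
Let $\rho_x=\im g_x$ and $\varphi_x:=\sqrt{N\nu/\rho_x}\,\psi_x$. For every $u\in C_c(\C_+\times\R)$ and $\theta\in\R$, we have in probability
\[
\bigl\langle\rho\,u(g,v)\,(e^{\ii\theta\varphi}-e^{-\theta^2/2})\bigr\rangle\longrightarrow0 .
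\]
\end{proposition}

\begin{proof}
We may assume that $|u|\le1$. Let $F(\theta):=\av{\rho\,u(g,v)e^{\ii\theta\varphi}}$. Since $|F|\le\av\rho$ and $|F'|^2\le\nu\av\rho$, it suffices to show that, for each $\theta$,
\begin{equation}\label{stein}
F'(\theta)+\theta F(\theta)\longrightarrow0\qquad\text{in probability.}
\end{equation}
Apply Proposition~\ref{prop:pert} with $\delta=K^{-6}$, and construct $H_\lambda$ by adding to $H^1$ an independent Cauchy potential of scale $L^{-2}$. We call a random quantity \emph{small} if it tends to zero in probability as $L\to\infty$ and then $K\to\infty$. Until the last step, $\rho$ and $\Pi$ refer to $G^0$.

\emph{Step 1: vectors orthogonal to $\psi$.} Let $P^1:=\ind{|H^1-E|\le\eta'}$ and $\zeta:=(H^1-E-\ii\eta')P^1\psi$. By \eqref{iso} at scale $L^{-2}$, \eqref{window} and \eqref{pert1},
\[
\E\norm{(1-P^1)\psi}^2\le C/K,\qquad\E\norm{(G^1-Y)^T\zeta}^2\le\frac{C\eta'^2L^2}N\,\E\hs{G^1-Y}^2\le C\delta .
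\]
Moreover, $b\cdot P^1\psi=\zeta\cdot G^1b$ and $\norm\zeta\le2\eta/K$. Call $b$ \emph{regular} if $\eta\norm{Yb}\le\sqrt{2K}\norm b$. We conclude that
\begin{equation}\label{orth}
\sup\bigl\{|b\cdot\psi|:\ b\text{ regular},\ \norm b\le1\bigr\}\quad\text{is small.}
\end{equation}

Let $P:=\ind{|H^0-E|\le K^2\eta}$, $a:=P\psi$ and $\Pi^1:=\im G^1$. By \eqref{lloyd} we have $\E\tr P\le CK^2N\eta$ and $\E\tr(\Pi^1-\Pi)=o(N)$. By \eqref{pert1}, $|\E\tr P(\Pi^1-\Pi)|\le CK\sqrt\delta\,N$. Therefore $\E\tr(1-P)\Pi^1\le CN/K^2$. By \eqref{iso} and \eqref{window}, $\E\norm{\psi-a}^2\le C/K$.

\emph{Step 2: the error in Stein's identity.} For $y\in\R^N$ set
\[
\varphi_x(y):=\sqrt{N\nu/\rho_x}\;y_x,\qquad X(y):=P\Bigl(\sqrt{\rho/(N\nu)}\;w\,e^{\ii\theta\varphi(y)}\Bigr),\qquad w_x:=u(G^0_{xx},v^0_x).
\]
Fix $T\ge1$ with $T^2>2\nu K^6/c$, where $c$ is the constant in \eqref{pert2}. Let
\[
f:=we^{\ii\theta\varphi(a)},\qquad f^\flat:=\nu^{-1}S_{rL}(\rho f).
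\]
By \eqref{C0}, $|f^\flat|\le C_0$ with probability tending to one. For fixed $k$ and sufficiently small $r$, Lemma~\ref{lem:LL}(ii) gives $\av{\rho(f-f^\flat)\ee_k}\to0$. By Proposition~\ref{prop:erg} and \eqref{window}, we can therefore choose $r$, depending on $K$ and $T$ but not on $L$, so that
\begin{equation}\label{flat}
T^2N^{-1}\hs{P(f-f^\flat)\Pi^{1/2}}^2\quad\text{is small.}
\end{equation}
Here it is essential that \eqref{erg} holds for all functions at once. The function $f^\flat$ is a trigonometric polynomial in $x/L$ of bounded degree. So there is a finite set $\mathcal F$ of such polynomials, independent of $L$, that with probability tending to one contains an element $f^\sharp$ with $|f^\sharp-f^\flat|\le1/(KT)$.

We shall show that the vector $b_0:=X(a)-\ii\theta Pf^\flat a$ is close to a regular vector.

\emph{Step 3: reconstruction from a noisy copy.} Let $Z:=(N\nu)^{-1/2}\Pi^{1/2}\gamma$, where $\gamma$ is an independent standard Gaussian vector. For $y\in\R^N$ and $f'\in\mathcal F$ define
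\[
b(y,f'):=e^{\theta^2T^2/2}X(y)-\ii\theta Pf'y .
\]
This function is determined by $H^0$. The variables $\varphi_x(Z)$ are standard Gaussians with correlations $r_{xy}=\Pi_{xy}/\sqrt{\rho_x\rho_y}$. Write
\[
e^{\theta^2T^2/2+\ii\theta T\varphi_x(Z)}=1+\ii\theta T\varphi_x(Z)+R_x .
\]
Then $\E_\gamma R_x\overline R_y=e^{\theta^2T^2r_{xy}}-1-\theta^2T^2r_{xy}$, which is at most $C_Tr_{xy}^2$. We have
\[
b(a+TZ,f^\sharp)-b_0=\ii\theta P(f^\flat-f^\sharp)(a+TZ)+\ii\theta TP(f-f^\flat)Z+P\bigl(\sqrt{\rho/(N\nu)}\,fR\bigr).
\]
The first term is small by the choice of $f^\sharp$, and the second by \eqref{flat}. On the support of $w$, the function $\rho$ is bounded above and below. Hence the $\E_\gamma$-mean square of the third term is at most
\[
\frac{C_T}N\sum_{x,y}|P_{xy}||G^0_{xy}|\min\{1,|G^0_{xy}|\}\le C_T\Bigl(\frac{\tr P}{N\eta}\Bigr)^{1/2}\Bigl(\frac1N\sum_{x,y}\eta|G^0_{xy}|^2\min\{1,|G^0_{xy}|^2\}\Bigr)^{1/2}.
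\]
By Lemma~\ref{lem:heavy}, this tends to zero as $L\to\infty$. So $\norm{b(a+TZ,f^\sharp)-b_0}$ is small.

Let $\mathcal B(y)$ be the event that $b(y,f')$ is not regular for some $f'\in\mathcal F$. Given $H^0$, the vector $Z$ is independent of $Y$. Hence \eqref{pert2} gives $\P(\mathcal B(TZ))\le|\mathcal F|e^{-cL}$. Now condition on everything except $\gamma$. The density of $a+TZ$ with respect to the law of $TZ$ has second moment
\[
\exp\bigl(N\nu\,T^{-2}\,a\cdot\Pi^{-1}a\bigr)\le\exp\bigl(2\nu K^6L/T^2\bigr),
\]
by \eqref{window}. The Cauchy--Schwarz inequality and the choice of $T$ give
\[
\P(\mathcal B(a+TZ))\le|\mathcal F|^{1/2}\exp\bigl(\nu K^6L/T^2-cL/2\bigr)\longrightarrow0 .
\]
Thus $b(a+TZ,f^\sharp)$ is regular with probability tending to one.

\emph{Step 4: conclusion.} With probability tending to one, $\norm{b_0}$ is bounded independently of $K$. By \eqref{orth}, the quantity
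\[
\psi\cdot b_0=\nu^{-1}\av{\rho f\varphi(a)}-\ii\theta\sum_xf^\flat_xa_x^2
\]
is therefore small. By \eqref{que}, the last sum differs by a small quantity from $\av{f^\flat}=\nu^{-1}\av{\rho f}$. Hence $\av{\rho f\varphi(a)}-\ii\theta\av{\rho f}$ is small. This expression is Lipschitz in $a$ on the unit ball, so we may replace $a$ by $\psi$. By Lemma~\ref{lem:LL}(iii) we may also replace $(G^0_{xx},v_x^0)$ by $(g_x,v_x)$. Indeed, $\sqrt{\rho_x}f_x$ and $\rho_xf_x$ are bounded continuous functions of $(G^0_{xx},v_x^0,\sqrt N\psi_x)$, compactly supported in the first two variables, and $\av{N\psi^2}=1$. The resulting expression is $-\ii(F'(\theta)+\theta F(\theta))$, whose law does not depend on $K$. This proves \eqref{stein}.
\end{proof}

\section{Proof of Theorem \ref{thm:GOE}}\label{sec:loop}

We use the case $\beta=1$ of the bulk characterization theorem of Bourgade and Huang.

\begin{theorem}[{\cite[Theorem 1.5]{BH}}]\label{thm:BH}
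Let $\fs$ be a random Nevanlinna function, extended by $\fs(\overline\zeta)=\overline{\fs(\zeta)}$, whose representing measure is a locally finite sum of unit masses, possibly repeated. Suppose that $\fs(\zeta)$ has moments of all orders, and that for all $p\ge1$ and $\zeta_1,\dots,\zeta_p\in\C\setminus\R$
\begin{equation}\label{loop}
\E\Bigl[\bigl(1+\fs(\zeta_1)^2+\fs'(\zeta_1)\bigr)\prod_{i\ge2}\fs(\zeta_i)+2\sum_{i\ge2}\partial_{\zeta_i}\frac{\fs(\zeta_1)-\fs(\zeta_i)}{\zeta_1-\zeta_i}\prod_{l\ne1,i}\fs(\zeta_l)\Bigr]=0 .
\end{equation}
Then this measure has the law of $\mathrm{Sine}_1$ with intensity $1/\pi$.
\end{theorem}

\subsection{Tightness}
Set $\xi_j:=N\nu(E_j-E)$ and $G^\zeta:=(H_\lambda-E-\zeta/(N\nu))^{-1}$, and define
\[
\fs_L(\zeta):=\sum_j\frac1{\xi_j-\zeta}-\frac1\nu\re\E(A-E-\ii\lambda)^{-1}_{00}.
\]
The sum equals $\nu^{-1}\av{G^\zeta_{xx}}$. For $y\ge1$, consider the martingale $\mathcal M:=\nu^{-1}\av{G_{xx}}$ along the flow ending at $(\lambda,y/(N\nu))$. Its initial value is bounded, and it concentrates around its mean by Lemma~\ref{lem:local}. Put $y':=N\nu\eta$. Since $|(G^2)_{uu}|\le\rho_u/\eta$, the jumps of $\mathcal M$ are at most $1/y'$. By \eqref{tau}, its predictable quadratic variation is at most $\int_y^\infty\sup\im\mathcal M\,\dd y'/y'^2$. The Burkholder--Rosenthal inequality therefore gives
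\begin{equation}\label{moments}
\limsup_{L\to\infty}\E|\fs_L(\ii y)-\ii|^p\le C_py^{-p/2}\qquad(p\ge2).
\end{equation}
Hence every subsequence has a further subsequence along which $\fs_L$ converges in law, locally uniformly, to a Nevanlinna function $\fs$ with moments of all orders. The point processes converge jointly to its representing measure, whose atoms we again call $\xi_j$. By \eqref{moments}, $\fs(\ii y)\to\ii$ in probability, so $\fs$ has no linear term. The number of points in a bounded interval is at most a constant times $\im\fs_L(\ii)$, so the correlation measures converge as well. It remains to verify \eqref{loop}.

\subsection{The resolvent at a typical site}
With $g$ and $\rho=\im g$ as in Proposition~\ref{prop:gauss}, define
\[
k_x(\zeta):=\frac{G^\zeta_{xx}-\re g_x}{\rho_x},\qquad\fk(\zeta):=\fs(\zeta)+\sum_j\frac{\gamma_j^2-1}{\xi_j-\zeta},
\]
where the $\gamma_j$ are standard Gaussians, independent of each other and of $\fs$.

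\begin{lemma}\label{lem:site}
Let $u\in C_c(\C_+\times\R)$, and let $F$ be a bounded continuous function of finitely many values and derivatives of its argument. Suppose that $\E u(g_0,v_0)\to\bar u$ along the subsequence. Then $\av{u(g_x,v_x)F(k_x)}$ converges in law to $\bar u\,\E_\gamma F(\fk)$, jointly with $\fs_L\to\fs$. The same holds for $F(k)k'(\zeta)$ in place of $F(k)$.
\end{lemma}

\begin{proof}
Set $\varphi_j(x):=\sqrt{N\nu/\rho_x}\,\psi_j(x)$, so that $G^\zeta_{xx}=\rho_x\sum_j\varphi_j(x)^2/(\xi_j-\zeta)$. Proposition~\ref{prop:gauss} applies uniformly to linear combinations of eigenvectors. By the Cram\'er--Wold theorem, for every fixed $y$ the variables $(\varphi_j(x):|\xi_j|\le y)$ are asymptotically independent standard Gaussians when $x$ is sampled with the weight $u(g_x,v_x)$, or with the weight $\rho_x$.

We first show that $k_x(\ii y)$ is close to $\ii$ for large $y$. We have
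\[
\im k_x(\ii y)\ge\sum_{|\xi_j|\le y^2}\frac{y\,\varphi_j(x)^2}{\xi_j^2+y^2}.
\]
In the limit, the right-hand side has conditional mean $\im\fs(\ii y)-O(\im\fs(\ii y^2)/y)$ and conditional variance at most $2\im\fs(\ii y)/y$. Hence $\E(\rho_0-\im G^{\ii y}_{00})_+\to0$ as $L\to\infty$ and then $y\to\infty$. Both variables have mean $\nu+o(1)$, so $\E|\rho_0-\im G^{\ii y}_{00}|\to0$. Let $\widehat g$ be the $00$-entry, at scale $L^{-2}$, of the flow ending at $G^{\ii y}$. Then $\widehat g\approx g_0$ by Lemma~\ref{lem:LL}(iii), and consequently $G^{\ii y}_{00}\approx\widehat g$ by Lemma~\ref{lem:hol}. This means that $k_x(\ii y)\to\ii$ in probability under either weight.

Now write
\[
k_x(\zeta)=k_x(\ii y)+\sum_j\varphi_j(x)^2\Bigl(\frac1{\xi_j-\zeta}-\frac1{\xi_j-\ii y}\Bigr).
\]
The terms with $|\xi_j|>y^2$ contribute at most $C\im k_x(\ii y^2)/y$. The function $\fk$ has the same decomposition, with $\gamma_j$ in place of $\varphi_j(x)$, and $\fk(\ii y)\to\ii$. Letting $L\to\infty$ and then $y\to\infty$ proves the first claim.

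For the second claim let $\im\zeta>0$; the other case follows by conjugation. We have $|k_x'(\zeta)|\le\im k_x(\zeta)/\im\zeta$. Moreover, $\E\av{\rho\im k(\zeta)}=\nu\,\E\im\fs_L(\zeta)$ converges to $\nu\,\E\im\fk(\zeta)$. So $\im k_x(\zeta)$ is uniformly integrable under the weight $\rho_x$, and hence under the weight $|u|\le C\rho_x$.
\end{proof}

\subsection{Integration by parts}
Write $\partial_x:=\partial/\partial v_x$. From $\partial_xG^\zeta_{xx}=-(G^\zeta_{xx})^2$ and $\partial_xg_x=-g_x^2$, and from $\partial_x\xi_j=\rho_x\varphi_j(x)^2$, we get
\begin{equation}\label{derivs}
\partial_xk_x(\zeta)=-\rho_x\bigl(1+k_x(\zeta)^2\bigr),\qquad\partial_x\fs_L(\zeta)=-\rho_xk_x'(\zeta).
\end{equation}
By Lemma~\ref{lem:LL}(i), we can choose a nonnegative $w\in C_c^\infty(\C_+)$ such that $\E\rho_0w(g_0)$ has a positive limit along a further subsequence. Let $F\in C_c^\infty(\C)$, and let $\Phi$ be a smooth compactly supported function of finitely many values of $\fs_L$. Let $\sigma$ be the logarithmic derivative of the Cauchy density of scale $\lambda$. Then
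\[
\E\,(\partial_x+\sigma(v_x))\bigl[w(g_x)F(k_x(\zeta_1))\Phi\bigr]=0 .
\]
We average this identity over $x$. The function $(\partial_x+\sigma(v_x))w(g_x)$ of $(g_x,v_x)$ is a uniform limit of functions in $C_c(\C_+\times\R)$, and it has mean zero. By Lemma~\ref{lem:site}, its contribution vanishes in the limit. To the other two terms we apply \eqref{derivs} and Lemma~\ref{lem:site}. With $\mathrm D$ denoting the real directional derivative, the result is
\begin{equation}\label{ibp}
\E\Bigl[\Phi\;\mathrm DF(\fk(\zeta_1))\bigl[1+\fk(\zeta_1)^2\bigr]+F(\fk(\zeta_1))\;\mathrm D\Phi[\fk']\Bigr]=0 .
\end{equation}
The values and derivatives of $\fs$ and $\fk$ have moments of all orders. So \eqref{ibp} extends to polynomials $F$ and $\Phi$.

Since $\gamma_j^2$ has variance $2$, we have $\E_\gamma\fk'=\fs'$ and
\[
\E_\gamma\fk(\zeta_1)^2=\fs(\zeta_1)^2+2\fs'(\zeta_1),\qquad\E_\gamma\fk(\zeta_1)\fk'(\zeta_i)=\fs(\zeta_1)\fs'(\zeta_i)+2\,\partial_{\zeta_i}\frac{\fs(\zeta_1)-\fs(\zeta_i)}{\zeta_1-\zeta_i}.
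\]
Take \eqref{ibp} with $F(k)=k$ and $\Phi=\prod_{i\ge2}\fs(\zeta_i)$, and subtract \eqref{ibp} with $F=1$ and $\Phi=\prod_{i\ge1}\fs(\zeta_i)$. The difference is \eqref{loop}. By Theorem~\ref{thm:BH}, every subsequential limit is $\mathrm{Sine}_1$. This proves Theorem~\ref{thm:GOE}.\qed

\appendix

\section{Elementary resolvent estimates}\label{app}

\begin{lemma}[Locality]\label{lem:local}
Let $B\subset B'$ be concentric cubes whose boundaries are at distance $r$, where $r$ is large and the side of $B'$ is at most $100r$. Consider two operators of the form $A+\diag(v-E-\ii\gamma)$, with real $v$, that agree on $B'$. Suppose that $\gamma\ge\eta$ everywhere and $\gamma\ge\eta_1$ on $B'\setminus B$, where $\eta\le\eta_1\le1$. Outside an event whose probability decays faster than any power of $r$, their inverses satisfy
\[
\norm{(G-G')\delta_x}\le C\eta^{-2}\sqrt r\,e^{-c\eta_1\sqrt r}\qquad(x\in B).
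\]
\end{lemma}

\begin{proof}
This is the Combes--Thomas argument. Outside the exceptional event, all entries of $A$ incident to $B'$ are at most $\sqrt r$ in absolute value. Let $h$ vanish within distance $r/4$ of $B$, increase with slope $c\eta_1/\sqrt r$ up to distance $r/2$, and be constant beyond. Conjugation by $e^h$ changes either operator by a term that is supported in $B'\setminus B$ and has norm at most $\eta_1/2$. The imaginary part thus remains below $-\eta/2$, so that $\norm{e^hG\delta_x}\le2/\eta$. Now restrict $G\delta_x$ to the sites within distance $3r/4$ of $B$, and apply the other operator. The result is $\delta_x$ up to an error of norm $C\eta^{-1}\sqrt r\,e^{-c\eta_1\sqrt r}$. The claim follows from $\norm{G'}\le1/\eta$.
\end{proof}

\begin{lemma}\label{lem:hol}
Let $Z$ and $z$ be families of random variables in $\C_+$ such that $\E[f(Z)|z]=f(z)$ for every bounded holomorphic $f$. If $\E|\im Z-\im z|\to0$, then $Z\approx z$.
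\end{lemma}

\begin{proof}
Condition on $z$, and write $(Z-\re z)/\im z=x+\ii y$. The function $2\ii/(x+\ii y+\ii)$ has mean $1$. Taking real parts, we find
\[
\E\,\frac{2x^2}{(1+y)(x^2+(1+y)^2)}=\E\,\frac2{1+y}-1\le\E|y-1| .
\]
Hence $Z-z\to0$ in probability on the event that $\im z$ lies in a given compact subset of $(0,\infty)$. This implies the claim.
\end{proof}

The potential has a bounded density. By the a priori bound of the fractional moment method \cite{AM}, we therefore have
\begin{equation}\label{frac}
\E|G_{xy}|^{1/4}\le C,
\end{equation}
uniformly in $x$, $y$, $L$ and admissible $(\mu,\eta)$. The same holds for the resolvent of every minor.

\begin{lemma}[Nearby sites are coupled]\label{lem:coupled}
For every $y\in\Z^3\setminus\{0\}$ and $\delta>0$ we have $\P(\rho_0\ge\delta,\ |\Pi_{0y}|\le\varepsilon)\to0$ as $\varepsilon\to0$, uniformly in large $L$ and admissible $(\mu,\eta)$.
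\end{lemma}

\begin{proof}
We first show that $1/|G_{0y}|$ is tight. Let $\mathcal P$ be a shortest path from $0$ to $y$ in the graph of nonzero off-diagonal entries of $A$. By \eqref{model} it exists and has bounded length. Let $B$ be a fixed cube that contains the $W$-neighbourhood of every possible $\mathcal P$. By Schur's formula, the restriction of $G$ to $B$ is $(K+\diag v)^{-1}$, where $K$ does not depend on $(v_u)_{u\in B}$. The entries of $K$ are tight by \eqref{frac}, and $K$ coincides with $A-E-\ii\eta$ on $\mathcal P\times\mathcal P$.

By Cramer's rule, $G_{0y}$ is a cofactor divided by a determinant, and the determinant is tight. The cofactor is affine in each $v_u$. Since $A$ is tridiagonal on $\mathcal P$, the coefficient of $\prod_{u\in B\setminus\mathcal P}v_u$ is, up to sign, the product of the entries of $A$ along $\mathcal P$. This product is almost surely nonzero. We apply the bound $\P(|\alpha v_u+\beta|\le\varepsilon|\alpha|)\le C\varepsilon$ to one variable after another, and conclude that the inverse of the cofactor is tight.

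Next, write $G_{00}=1/(v_0-\Sigma)$ and $G_{0y}=fG_{00}$, where $\Sigma$ and $f$ do not depend on $v_0$. Then
\[
\Pi_{0y}=|G_{00}|^2\bigl(\alpha(v_0-\re\Sigma)+\beta\bigr),\qquad\alpha:=\im f,\qquad\beta:=\im\Sigma\,\re f .
\]
On the event $\rho_0\ge\delta$ we have $|G_{00}|\ge\delta$, $|v_0-\re\Sigma|\le1/\delta$ and $\im\Sigma\ge\delta/|G_{00}|^2$. By the tightness of $|G_{00}|$ and $1/|G_{0y}|$, we may assume there, up to an event of arbitrarily small probability, that $|\alpha|+|\beta|\ge c_1$ for some constant $c_1>0$. We may also assume that $\delta\le1$. If $|\alpha|\le c_1\delta/4$, then $|\Pi_{0y}|\ge c_1\delta^2/2$. Otherwise, the set of $v_0$ for which $\rho_0\ge\delta$ and $|\Pi_{0y}|\le\varepsilon$ has probability at most $C\varepsilon/(c_1\delta^3)$.
\end{proof}

\end{document}
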